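\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{url,hyperref}
\usepackage[centering,textwidth=6in,textheight=9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[]{Invariant tori for geodesic flows on nearly round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study geodesic flows near the round $2$-sphere, with no genericity assumption. We prove that, for some finite $k$, every smooth metric $C^k$-close to the round one either has all its geodesics closed, or has invariant tori filling a set of positive measure. In particular, no such geodesic flow is ergodic or has a dense orbit. The same method shows that on a closed surface of positive genus, no Hamiltonian diffeomorphism $C^k$-close to the identity has a dense orbit.
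\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $\phi_t$ be a smooth volume-preserving flow on a closed $3$-manifold $Y$. The flow is \emph{ergodic} if every measurable invariant set has zero or full volume, and \emph{transitive} if it has a dense orbit. Ergodic flows are transitive. Since the work of Kolmogorov, Arnold and Moser, the basic obstruction to both properties has been the persistence of invariant tori. KAM theory produces such tori near an integrable flow that \emph{twists}, meaning that the ratio of the frequencies changes from one torus to the next. A periodic flow does not twist at all, and Anosov and Katok \cite{AK,Kat} discovered that the conclusion can then fail completely: some periodic systems are $C^\infty$ limits of ergodic ones.

This paper concerns the best known periodic flow in geometry, the geodesic flow of the round sphere. All metrics, forms and maps are assumed to be $C^\infty$.

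\begin{definition}
A metric on $S^2$ is \emph{convex} if its curvature is positive. It is \emph{Zoll} if all its geodesics are closed and have the same prime length.
\end{definition}

Ergodic geodesic flows on $S^2$ were constructed by Donnay \cite{Don} and by Burns and Gerber \cite{BG}. Their examples depend on large regions of negative curvature. Convex spheres also display a good deal of chaos. Knieper and Weiss \cite{KW} proved that a $C^\infty$ open and dense set of them have positive topological entropy. Xia and Zhang \cite{XZ} proved that on a generic convex sphere every hyperbolic closed geodesic has transverse homoclinic intersections, and Contreras and Oliveira \cite{CO} extended this to all closed surfaces. The resulting horseshoes have measure zero. Knieper and Weiss asked whether the geodesic flow of a convex sphere can be ergodic, or have positive entropy for the Liouville measure.

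A natural place to look for examples is near the round metric, and several results point that way. Katok \cite{Kat} constructed non-reversible Finsler metrics with ergodic geodesic flow arbitrarily close to it. Burns and Weiss \cite{BW} found Riemannian metrics near the round $S^n$, $n\ge3$, with nearly dense orbits. Very recently, Riemannian metrics with positive Liouville entropy were found in every $C^\infty$ neighborhood of the round $S^2$, see \cite{Pre}. We show that for ergodicity this search cannot succeed.

\begin{definition}
A \emph{KAM torus} of a flow on $Y$ is an embedded invariant $2$-torus on which the flow has a global cross-section, with return map conjugate to a Diophantine rotation. A \emph{KAM region} is a compact invariant subset of $Y$, homeomorphic to $\bT^2\times[0,1]$, in which KAM tori fill a set of positive volume.
\end{definition}

A KAM region and its complement both have interior points. So a flow with a KAM region is not transitive.

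\begin{thm}\label{main}
There is an integer $k$ such that the round metric on $S^2$, and more generally each Zoll metric, has a $C^k$ neighborhood $\cU$ in which every metric $g$ has the following properties:
\begin{enumerate}
\item either $g$ is Zoll, or its geodesic flow has a KAM region;
\item the geodesic flow of $g$ on the unit tangent bundle is neither ergodic nor transitive.
\end{enumerate}
The same holds in the class of reversible Finsler metrics.
\end{thm}

The point of the theorem is that it applies to \emph{every} metric in $\cU$. For an open and dense subset of $\cU$ the conclusion is classical: there is a non-hyperbolic closed geodesic (see \cite{BTZ} for pinched metrics), a perturbation makes it elliptic with twist \cite{KT}, and Moser's theorem \cite{Mos} applies. One can also make its rotation number Diophantine and use Herman's Last Geometric Theorem \cite{FK}, as is done in \cite{XZ}. These arguments work equally well for non-reversible Finsler metrics, where Katok's examples exist, so they cannot exclude exceptional metrics. There is also no lower bound for the twist on $\cU$, since the round metric lies in an infinite-dimensional family of Zoll metrics \cite{Gui}.

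Theorem \ref{main} follows from a KAM theorem in which the twist condition is replaced by a count of closed orbits. A contact form is \emph{Zoll} if all its Reeb orbits are closed with the same minimal period, which we normalize to be $1$.

\begin{thm}\label{reeb}
There is an integer $k$ with the following property. Let $\alpha_0$ be a Zoll contact form on a closed connected $3$-manifold, and let $\alpha$ be a contact form sufficiently $C^k$-close to $\alpha_0$. If $\alpha$ has at least three closed Reeb orbits of period less than $3/2$, then either $\alpha$ is Zoll or its Reeb flow has a KAM region.
\end{thm}

\begin{thm}\label{maps}
There is an integer $k$ with the following property. Let $(\Sigma,\omega)$ be a closed connected symplectic surface, and let $f\neq\mathrm{id}$ be a Hamiltonian diffeomorphism sufficiently $C^k$-close to the identity. If $\Sigma=S^2$, assume that $f$ has at least three fixed points. Then $f$ has invariant circles filling a set of positive area, and $f$ is not transitive.
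\end{thm}

The examples of \cite{AK,Kat} show that `three' cannot be replaced by `two' in either theorem. Translations of $\bT^2$ show that `Hamiltonian' cannot be replaced by `area-preserving'.

\subsection*{Summary of the proof}
The orbits of the periodic flow form a surface $\Sigma$. A nearby flow drifts slowly over $\Sigma$, along the level curves of a function $H$. Let $\eps$ be the size of this drift. It may be far smaller than the perturbation, so we first use a normal form of Abbondandolo and Benedetti, in which the non-integrable part is also bounded by $\eps$ (see \S\ref{sec-nf}). Averaging then reduces that part to $\eps^M$, for any fixed $M$ (see \S\ref{sec-av}). This step is standard, see for example \cite{Nei}.

It remains to find a level curve of $H$ with twist, all the relevant quantities being bounded by powers of $\eps$ \emph{that do not depend on $M$}. This is Proposition \ref{twist}, the main new ingredient. It is well known that a hyperbolic singularity creates twist \cite{Kno,Zun}. Here, however, $H$ may be arbitrarily degenerate, and different singularities might cancel each other. We follow an annulus of level curves without twist as far as possible. The bound on the period forces every critical point that the annulus approaches to be nondegenerate. At an end of the annulus, all nearby saddles contribute twist of the same sign, so there are none. Hence the annulus closes up to a sphere, and the flow has at most two short closed orbits. In all other cases we can apply the invariant curve theorem (see \S\ref{sec-tm}).

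\begin{remark}
Reversibility is used only once, to double the number of short closed geodesics. Closeness in a high norm is used throughout, and we do not try to optimize $k$. In particular, we do not decide whether there is an ergodic convex sphere that is $C^k$-far from all Zoll metrics.
\end{remark}

\section{Preliminaries}\label{sec-pre}

Let $\bT=\bR/\bZ$. We fix a closed connected surface $\Sigma$ with an area form $\omega$, and a principal $\bT$-bundle $\pi:Y\to\Sigma$ whose action is generated by the vector field $R$. Functions and forms on $\Sigma$ are identified with their pullbacks to $Y$. We also fix a connection form $\alpha_0$, and write $\varpi=d\alpha_0$. Two cases are needed:
\begin{itemize}
\item $\alpha_0$ is a Zoll contact form, $R$ is its Reeb field, $\Sigma$ is the orbit space and $\varpi=\omega$;
\item $Y=\Sigma\times\bT$, $\alpha_0=dt$ and $\varpi=0$.
\end{itemize}
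We write $\|\cdot\|_j$ for the $C^j$ norm. The letter $C$, and the constants in $O(\cdot)$, may change from line to line. They never depend on the perturbation. An \emph{absolute} constant does not depend on $(Y,\alpha_0,\omega)$ either.

\subsection{Geodesic flow}\label{sec-geo}
Let $F$ be a Finsler metric on $S^2$, for example $F=\sqrt g$. We identify its unit tangent bundle with $Y=(TS^2\backslash 0)/\bR_+$. The geodesic flow is the Reeb flow of the contact form $\alpha_F=\sum_i F_{v^i}\,dx^i$. This form is Zoll exactly when $F$ is, and $C^{k+1}$-close metrics give $C^k$-close forms.

If $F$ is reversible, that is, $F(x,-v)=F(x,v)$, then a closed geodesic traversed backward gives a closed orbit with the same period. The two orbits are different, since an identity $\gamma(s-t)=\gamma(t)$ would force $\dot\gamma(s/2)=0$.

\subsection{Flows close to a circle action}\label{sec-flow}
For a $C^1$-small $1$-form $\beta$ on $Y$, set $\Omega_\beta=\omega+d\beta$. Let $V_\beta$ be the vector field defined by
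\[
\iota_{V_\beta}\Omega_\beta=0,\qquad \alpha_0(V_\beta)=1 .
\]
It is close to $R$. A closed orbit is called \emph{short} if its minimal period is less than $3/2$. The period of a short orbit is then close to $1$, and the orbit goes once around a fiber. So this notion is unchanged by conjugacies $C^1$-close to the identity and by time changes close to $1$. The existence of a KAM region is unchanged by all smooth conjugacies and time changes.

Let $\bar\beta$ be the average of $\beta$ under the action of $\bT$, and $\tilde\beta=\beta-\bar\beta$. We can write $\bar\beta=H\alpha_0+\zeta$, where $H=H_\beta$ is a function and $\zeta$ is a $1$-form on $\Sigma$. Then
\begin{equation}\label{model}
\Omega_{\bar\beta}=dH\wedge\alpha_0+\omega',\qquad \omega':=\omega+H\varpi+d\zeta,
\qquad V_{\bar\beta}=R+X^{\rm hor}.
\end{equation}
Here $\omega'$ is an area form close to $\omega$, the field $X$ on $\Sigma$ is given by $\iota_X\omega'=dH$, and $X^{\rm hor}$ is its lift to $\ker\alpha_0$. In particular, $H$ is a first integral of $V_{\bar\beta}$.

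\subsection{A normal form}\label{sec-nf}
The following is part of the normal form theorem of Abbondandolo and Benedetti \cite{AB}, which builds on work of Bottkol \cite{Bot}.

\begin{pro}[\cite{AB}]\label{normal}
Let $\alpha_0$ be a Zoll contact form, $k\ge1$ and $\delta>0$. If $\alpha$ is sufficiently $C^{k+2}$-close to $\alpha_0$, then there is a diffeomorphism $u$ of $Y$ such that
\[
u^*\alpha=S\alpha_0+\eta+d\varphi,\qquad \eta(R)=0,\qquad \iota_Rd\eta=\cF[dS].
\]
Here $S$ is a $\bT$-invariant function, $\varphi$ is a function, $\eta$ is a $1$-form and $\cF$ is an endomorphism of $T^*Y$. Moreover, $u$ is $\delta$-close to the identity in $C^k$, and $\|S-1\|_k$, $\|\eta\|_k$, $\|\cF\|_k$ are less than $\delta$.
\end{pro}

\subsection{The invariant curve theorem}\label{sec-kam}
We use Moser's theorem \cite{Mos}, together with the usual measure estimate, in the following form. See \cite{Her,Pos}.

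\medskip
\noindent{\bf Invariant Curve Theorem.}
{\it There are an integer $l$ and $\delta_0>0$ with the following property. Let $\Psi:\bT\times[-2,2]\to\bT\times\bR$ be a smooth embedding, exact symplectic for $dy\wedge d\theta$, which is $\delta_0$-close in $C^l$ to the map $(\theta,y)\mapsto(\theta+\theta_*+y,y)$ for some $\theta_*\in\bT$. Then a subset of $\bT\times[-1,1]$ of positive area is filled by $\Psi$-invariant $C^1$ graphs over $\bT$, on each of which $\Psi$ is conjugate to a Diophantine rotation.}

\section{Twist of Hamiltonian flows on surfaces}\label{sec-twist}

In this section $\omega'$ is any area form in a small fixed $C^5$ neighborhood of $\omega$. We give $\Sigma$ the metric, in a fixed conformal class, whose area form is $\omega'$. These metrics have uniformly bounded geometry.

For a function $H$ on $\Sigma$, let $\xi=\nabla H$ be its gradient and $B=\nabla\xi$ its Hessian, a field of symmetric endomorphisms. The Hamiltonian field is $X=J\xi$, where $J$ is a rotation by a right angle. Hence $\nabla X=JB$ has trace zero and determinant $\det B$.

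Closed orbits of $X$ are understood to be nonconstant. Each closed orbit $c$ belongs to a family $c_E\subset\{H=E\}$ of closed orbits. We denote the period by $T$, and its derivative in $E$ by $T'$. If $Z$ is any vector field near $c$ with $dH(Z)=1$, then
\begin{equation}\label{Tprime}
T'=\oint_c\dv Z\,dt .
\end{equation}
Indeed, the area between $c_E$ and $c_{E+h}$ is $\int_E^{E+h}T$, and the time-$s$ map of $Z$ takes $c_E$ to $c_{E+s}$. Formula \eqref{Tprime} follows by differentiating in $s$ and in $h$.

\begin{pro}\label{twist}
There is an absolute constant $A\ge10$ such that the following holds for all small $\eps>0$. Set
\[
\tau=\eps^{-3},\qquad \kappa=\tau^{-A}.
\]
If $\|H\|_3\le1$ and $\|dH\|_0\ge\eps/2$, then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a closed orbit on which $|\xi|\ge\kappa$, and for which $T\le\tau$ and $|T'|\ge3T+1$;
\item[(b)] there are two critical points $p_\pm$ with $\det B(p_\pm)\ge\tau^{-2}/2$, such that $|\xi|\ge\kappa$ outside the two disjoint balls of radius $\tau^{-6}$ centered at $p_\pm$.
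\end{enumerate}
\end{pro}

We keep these hypotheses for the rest of the section. The first lemma says that an orbit of moderate period cannot be very slow at a point where the Hessian is nearly degenerate.

\begin{lem}\label{slow}
Let $c$ be a closed orbit with $T\le\tau$, and let $x\in c$ satisfy $s:=|\xi(x)|\le\tau^{-7}$. Then either $\det B(x)\le-\tau^{-2}$, or $\det B(x)\ge\tau^{-2}$ and $c$ lies within distance $C\tau^2s$ of $x$.
\end{lem}
\begin{proof}
Assume $\det B(x)>-\tau^{-2}$. In normal coordinates centered at $x$, the map $DX$ is $C$-Lipschitz and $L:=DX(0)=JB(x)$. We have $L^2=\mu^2I$ with $\mu^2=-\det B(x)$, so
\[
e^{tL}=\cosh(\mu t)\,I+\frac{\sinh(\mu t)}{\mu}\,L .
\]
Either $\mu$ is imaginary or $|\mu|\tau\le1$. Hence $\|e^{tL}\|\le C_1\tau$ for $|t|\le\tau$, for some constant $C_1\ge1$.

Let $z(t)$ be the orbit with $z(0)=0$, and $v=\dot z$. Then $\dot v=DX(z)v$ and $|v(0)|=s$. As long as $t\le T$ and $|v|\le2C_1\tau s$ on $[0,t]$, we have $|z|\le2C_1\tau^2s$. Variation of constants then gives
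\begin{equation}\label{duh}
|v(t)-e^{tL}v(0)|\le C\,\tau\cdot\tau\cdot\tau^2s\cdot\tau s\le C\tau^{-2}s .
\end{equation}
This improves the assumed bound on $|v|$. So all these estimates hold on $[0,T]$, and $c$ lies within $2C_1\tau^2s$ of $x$.

Suppose that also $\det B(x)<\tau^{-2}$. Then $|\mu|T\le1$, and $Q=\int_0^Te^{tL}dt$ satisfies
\[
\det Q=T^2\Big(\frac{\sinh(\mu T/2)}{\mu T/2}\Big)^2\ge\frac{T^2}{2},\qquad \|Q\|\le C_1\tau T .
\]
Therefore $|Qv(0)|\ge Ts/(2C_1\tau)$. But $\int_0^Tv\,dt=0$ since the orbit is closed, so \eqref{duh} gives $|Qv(0)|\le CT\tau^{-2}s$. This is impossible for large $\tau$.
\end{proof}

Where $B$ is invertible, we set
\[
q=\langle B^{-1}\xi,\xi\rangle .
\]
For a quadratic function, $q/2$ is the height above the critical value. The next lemma is an approximate version of this fact.

\begin{lem}\label{newton}
Let $|\det B(x)|\ge\tau^{-2}$ and $s:=|\xi(x)|\le\tau^{-7}$. Then the solution of $\dot y=-B^{-1}\xi$, $y(0)=x$, converges as $t\to+\infty$ to a critical point $p$ with $|\det B(p)|\ge\tau^{-2}/2$. For all $t\ge0$,
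\[
|H(y(t))-H(x)|\le C\tau^2s^2,\qquad
\frac{d}{dt}H(y(t))=-e^{-2t}\big(q(x)+O(\tau^6s^3)\big).
\]
\end{lem}
\begin{proof}
On the ball of radius $\tau^{-3}$ around $x$ we have $|\det B|\ge\tau^{-2}/2$, $\|B^{-1}\|\le C\tau^2$ and $\|\nabla B^{-1}\|\le C\tau^4$. The covariant derivative of $\xi$ along the path is $B\dot y=-\xi$. So $\xi(y(t))$ is $e^{-t}$ times the parallel transport of $\xi(x)$. Hence the path has length at most $C\tau^2s$, stays in the ball, and converges to a zero of $\xi$. Along it, $B^{-1}$ changes by at most $C\tau^6s$ in a parallel frame. Both estimates now follow from $\frac{d}{dt}H(y)=-q(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
We assume that (a) fails, and prove (b). In this proof $P$ denotes a power $\tau^a$ with an absolute exponent $a$. The exponent may change from line to line, but it does not depend on $A$. There are finitely many such exponents, and $A$ is taken large compared with all of them.

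\smallskip
\noindent{\it Step 1. A first orbit.}
Since $\|H\|_2\le1$ and $\|dH\|_0\ge\eps/2$, the interval $H(\Sigma)$ has length at least $\eps^2/C$. For a regular value $E$, consider the sum of the periods of the components of $\{H=E\}$. Its integral in $E$ is at most the area of $\Sigma$. By Sard's theorem, there is therefore a set of regular values, of measure at least $\eps^2/C$, at which all periods are at most $C\eps^{-2}$.

Critical points with $|\det B|\ge\tau^{-2}/2$ are at mutual distance at least $\tau^{-2}/C$, so there are at most $C\tau^4$ of them. Suppose a closed orbit with $T\le\tau$ contains a point with $|\xi|\le\tau^{-7}$. By Lemmas \ref{slow} and \ref{newton}, its level is within $C\tau^{-12}$ of the value of $H$ at one of these critical points. Such levels have total measure at most $C\tau^{-8}$, which is much less than $\eps^2$. So there is a closed orbit $c_0$, at some level $E_0$, with
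\[
T(c_0)\le C\eps^{-2},\qquad |\xi|>\tau^{-7}\ \text{ on } c_0 .
\]

\noindent{\it Step 2. An annulus without twist.}
Move $c_0$ by the flow of $Z_0=\xi/|\xi|^2$, forward and backward. In each direction, stop at the first orbit on which $\min|\xi|=\kappa$. This must happen, since $H$ is bounded. We obtain a compact embedded annulus $\cA$ made of closed orbits, with $|\xi|\ge\kappa$ on $\cA$. Its boundary consists of two orbits $c_\pm$ at levels $E_-<E_0<E_+$. Along $Z_0$, the derivative of $|\xi|^2$ is $2\langle B\xi,\xi\rangle/|\xi|^2$, which is bounded. Hence
\begin{equation}\label{height}
E_+-E_-\ge\tau^{-14}/C .
\end{equation}
As long as $T\le\tau$, the failure of (a) gives $|T'|<3T+1$, and so $T\le C(T(c_0)+1)<\tau$. By continuity,
\begin{equation}\label{notwist}
T<\tau\quad\text{and}\quad |T'|<3\tau+1\qquad\text{for all orbits in }\cA .
\end{equation}

Call a point of $c_\pm$ \emph{slow} if $|\xi|\le\tau^{-9}$ there. We claim that each of $c_\pm$ has a slow point with $\det B\ge\tau^{-2}$. Changing the sign of $H$ exchanges the two ends, so it is enough to treat $c_+$. Suppose the claim fails. By Lemma \ref{slow},
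\begin{equation}\label{saddle}
\det B\le-\tau^{-2}\quad\text{at every slow point of } c_+ .
\end{equation}
In the next two steps we show that this contradicts \eqref{notwist}.

\smallskip
\noindent{\it Step 3. The nearby saddles lie above the annulus.}
We prove that
\begin{equation}\label{sign}
q\le P|\xi|^3\quad\text{at every slow point of } c_+ .
\end{equation}
Suppose that $q(x)>\tau^7|\xi(x)|^3$ at such a point $x$, and let $y(t)$ be the path of Lemma \ref{newton}. Then $H$ has negative derivative along the whole path, and decreases in total by at most $C\tau^{-16}$. The path enters the interior of $\cA$ at once. By \eqref{height}, we have $E_-<H(y(t))<E_+$ for all $t>0$, so the path never meets $\partial\cA$ again. Its limit is then a critical point in $\cA$, which is impossible.

\smallskip
\noindent{\it Step 4. The twist of $c_+$.}
We choose the field $Z$ in \eqref{Tprime} so that the leading term of $\dv Z$ has a sign. Let $\chi_0:\bR\to[0,1]$ be a smooth function equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[-1/4,\infty)$. Put $\chi=\chi_0(\tau^2\det B)$, $|B|=(B^2)^{1/2}$, and
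\[
G=\chi\,|B|^{-1}+(1-\chi)I,\qquad N=\langle G\xi,\xi\rangle,\qquad Z=\frac{G\xi}{N}.
\]
Then $G$ is symmetric and positive definite, with $\|G\|_1+\|G^{-1}\|_0\le P$. So $|\xi|^2/P\le N\le P|\xi|^2$, and $dH(Z)=1$. Differentiating $Z$, and collecting the terms that contain $\nabla G$ in the error, we get
\[
\dv Z=\frac{\tr(GB)}{N}-\frac{2\langle GBG\xi,\xi\rangle}{N^2}+O\Big(\frac{P}{|\xi|}\Big).
\]
At points of $c_+$ that are not slow, this gives $|\dv Z|\le P$. Near a slow point, \eqref{saddle} shows that $G=|B|^{-1}$ and that the eigenvalues of $B$ have opposite signs. Thus $\tr(GB)=0$ and $GBG=B^{-1}$, so
\begin{equation}\label{div}
\dv Z=-\frac{2q}{N^2}+O\Big(\frac{P}{|\xi|}\Big).
\end{equation}
Using \eqref{sign}, we conclude that
\begin{equation}\label{lower}
\dv Z\ge-P/\kappa\quad\text{everywhere on } c_+ .
\end{equation}

We now find an arc on which $\dv Z$ is much larger. Let $x_*$ be a minimum point of $N$ on $c_+$, and $s=|\xi(x_*)|$. Since $\min_{c_+}|\xi|=\kappa$, we have $\kappa\le s\le P\kappa$. In particular $x_*$ is slow. In an orthonormal eigenbasis at $x_*$, write $B=\mathrm{diag}(\lambda_1,-\lambda_2)$ with $\lambda_i>0$, and $\xi=(\xi_1,\xi_2)$. Then
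\[
N=\frac{\xi_1^2}{\lambda_1}+\frac{\xi_2^2}{\lambda_2},\qquad
q=\frac{\xi_1^2}{\lambda_1}-\frac{\xi_2^2}{\lambda_2}.
\]
The covariant derivative of $\xi$ along the orbit is $BJ\xi$. Hence at $x_*$,
\[
0=\dot N=2\langle|B|^{-1}\xi,BJ\xi\rangle+O(Ps^3)=\pm4\xi_1\xi_2+O(Ps^3).
\]
It follows that $N^2-q^2=4\xi_1^2\xi_2^2/(\lambda_1\lambda_2)\le Ps^6$. Since $N\ge s^2/P$ and $A$ is large, this forces $|q|\ge N/2$. By \eqref{sign}, $q$ must be negative. So $q(x_*)\le-s^2/P$.

The periods of closed orbits of a $C$-Lipschitz vector field are bounded below by a constant $t_0>0$. On the arc of $c_+$ that starts at $x_*$ and has duration $t_0$, we have $s/C\le|\xi|\le Cs$. So this arc consists of slow points, and on it
\[
\dot q=2\langle B^{-1}\xi,BJ\xi\rangle+O(Ps^3)=O(Ps^3).
\]
Thus $q\le-s^2/P$ and $N\le Ps^2$ on the whole arc, and \eqref{div} gives $\dv Z\ge1/(P\kappa^2)$ there. Combining this with \eqref{Tprime} and \eqref{lower}, we obtain
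\[
T'(c_+)\ge\frac{t_0}{P\kappa^2}-\frac{P\tau}{\kappa}>3\tau+1,
\]
provided $A$ is large. This contradicts \eqref{notwist}, and proves the claim of Step 2.

\smallskip
\noindent{\it Step 5. Closing the annulus.}
By the claim and Lemma \ref{slow}, the orbit $c_\pm$ has diameter at most $C\tau^{-7}$, and so $\det B>0$ on all of it. Apply Lemma \ref{slow} again, at a point $x_\pm\in c_\pm$ where $|\xi|=\kappa$. We see that $c_\pm$ bounds a disk $D_\pm$ within distance $C\tau^2\kappa$ of $x_\pm$. On this disk, $\det B\ge\tau^{-2}/2$ and $|\xi|<\tau^{-7}$.

In particular $c_0$ does not meet $D_\pm$. Since $\cA\backslash c_\pm$ is connected, it lies outside $D_\pm$. So the two disks are disjoint, and $D_-\cup\cA\cup D_+$ is a closed surface, which must be $\Sigma$. As $H$ is constant on $c_\pm$, it has a critical point $p_\pm\in D_\pm$. The ball of radius $\tau^{-6}$ around $p_\pm$ contains $D_\pm$, and the two balls are disjoint by the separation noted in Step 1. This proves (b).
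\end{proof}

\section{Invariant tori near periodic flows}\label{sec-tori}

We return to the setting of \S\ref{sec-flow}. All three theorems will be deduced from the following statement.

\begin{pro}\label{key}
There is an absolute integer $k$ such that, for each $C_0$, there is $\delta>0$ with the following property. Let $\beta$ be a $1$-form on $Y$ with
\begin{equation}\label{hyp}
\|\beta\|_k\le\delta,\qquad \eps:=\|dH_\beta\|_0>0,\qquad \|\tilde\beta\|_0\le C_0\eps .
\end{equation}
If $V_\beta$ has at least three short orbits, then it has a KAM region.
\end{pro}

The constants are chosen in the following order. Let $l$ be the integer of \S\ref{sec-kam}, and $r=l+10$. Let $A$ be given by Proposition \ref{twist}. An absolute integer $M>3A$ will be fixed in Lemma \ref{tori}, in terms of $l$ and $A$. Then we set $k=3(r+4M)+1$. Finally we take $\delta$ small. Note that $\eps\le C\delta$.

\subsection{Averaging}\label{sec-av}

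\begin{lem}\label{average}
Assume \eqref{hyp}. There are a diffeomorphism $\psi$ of $Y$, at $C^1$ distance $O(\eps^{2/3})$ from the identity, and a $1$-form $\beta_*$ such that
\[
\psi^*\Omega_\beta=\Omega_{\beta_*},\qquad
\|\bar\beta_*-\bar\beta\|_r\le C\eps^{4/3},\qquad \|\tilde\beta_*\|_r\le\eps^M .
\]
\end{lem}
\begin{proof}
We first describe one step, for a form $\beta$ that is small in $C^j$, $j\ge3$. The function $\tilde\beta(R)$ has zero mean on each fiber, so there is a unique function $\varphi$ with zero fiber means and $d\varphi(R)=\tilde\beta(R)$. Put $\sigma=\tilde\beta-d\varphi$. Then $\sigma(R)=0$, $\|\sigma\|_{j-1}\le C\|\tilde\beta\|_j$, and by \eqref{model},
\[
\Omega_\beta=dH\wedge\alpha_0+\omega'+d\sigma .
\]
Let $W$ be the vector field in $\ker\alpha_0$ with $\iota_W\omega'=-\sigma$, and $\psi_t$ its flow. We have $\|W\|_{j-1}\le C\|\tilde\beta\|_j$ and $\iota_W\Omega_\beta=-\sigma+dH(W)\alpha_0+\iota_Wd\sigma$. Cartan's formula gives $\psi_1^*\Omega_\beta=\Omega_{\bar\beta+\rho}$, where
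\[
\rho=\int_0^1\Big(\sigma-\psi_t^*\sigma+\psi_t^*\big(dH(W)\alpha_0+\iota_Wd\sigma\big)\Big)dt .
\]
Since $\psi_t^*\sigma-\sigma=\int_0^t\psi_s^*\mathcal{L}_W\sigma\,ds$, it follows that
\begin{equation}\label{step}
\|\rho\|_{j-2}\le C\|\tilde\beta\|_j\big(\|\tilde\beta\|_j+\|dH\|_{j-1}\big).
\end{equation}

Now let $j=r+4M$, so that $k=3j+1$. By \eqref{hyp} and interpolation between $C^0$ and $C^{3j}$, both $\|\tilde\beta\|_j$ and $\|dH\|_j$ are $O(\eps^{2/3})$. Repeat the step above, and let $\beta_n$ be the form obtained after $n$ steps. By induction, \eqref{step} gives
\[
\|\tilde\beta_n\|_{j-2n}\le C\eps^{2(n+1)/3},\qquad \|\bar\beta_n-\bar\beta\|_{j-2n}\le C\eps^{4/3}.
\]
We take $\beta_*=\beta_{2M}$, and let $\psi$ be the composition of the $2M$ diffeomorphisms.
\end{proof}

From now on, $H$, $\omega'$ and $X$ are the objects associated with $\bar\beta_*$ in \eqref{model}. We write $V=V_{\beta_*}$ and $\bar V=V_{\bar\beta_*}$. Then $\|\bar\beta_*\|_r$ is small, and
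\begin{equation}\label{close}
\|dH\|_0\ge\eps/2,\qquad \|V-\bar V\|_{r-1}\le C\eps^M .
\end{equation}
So Proposition \ref{twist} applies to $H$. We treat its two alternatives in turn.

\subsection{Counting short orbits}

\begin{lem}\label{two}
If alternative {\rm(b)} holds, then $V$ has at most two short orbits.
\end{lem}
\begin{proof}
Fix finitely many local sections of $\pi$, over disks whose concentric halves cover $\Sigma$, and consider all their translates by $\bT$. We identify each section with its disk. Let $\cP$ and $\bar\cP$ be the return maps of $V$ and $\bar V$ to such a section. By \eqref{model}, $\bar\cP(x)$ is the image of $x$ under the flow of $X$ for a time $t(x)$ close to $1$. By \eqref{close}, $\|\cP-\bar\cP\|_1\le C\eps^M$.

Since $X$ is $C^1$-small, $\bar\cP$ moves $x$ by at least $|\xi(x)|/C$. So every fixed point of $\cP$ satisfies $|\xi|\le C\eps^M<\kappa$. Each point of a short orbit is a fixed point for one of our sections. Hence each short orbit projects into one of the two balls in (b).

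Let $p$ be the center of one of these balls, and use one section over it. Set $L=DX(p)$. In normal coordinates on the ball,
\[
D\cP-I=e^{t(p)L}-I+O(\tau^{-6}).
\]
The matrix $L$ is small and $\det L\ge\tau^{-2}/2$. So the inverse of $e^{t(p)L}-I$ has norm at most $C\tau^2$. It follows that $\cP-\mathrm{id}$ is injective on the ball, and at most one short orbit lies over it.
\end{proof}

\subsection{The twist map}\label{sec-tm}

\begin{lem}\label{tori}
If $M$ is large enough and alternative {\rm(a)} holds, then $V$ has a KAM region.
\end{lem}
\begin{proof}
In this proof $P$ denotes a power $\eps^{-a}$, where $a$ depends only on $l$ and $A$. It may change from line to line, and does not depend on $M$. Let $c$ be the orbit given by (a), $E_1$ its level and $h=H-E_1$.

We first build coordinates with polynomial bounds. Parametrize $c$ by arclength $\ell\in\bR$, in the direction of $X$. Its length is $\ell_0\le C\tau$. Moving $c(\ell)$ by the flow of $Z_0=\xi/|\xi|^2$ for time $h$, with $|h|\le\kappa^3$, we get coordinates $(\ell,h)$ on an embedded annulus around $c$. On this annulus $|\xi|\ge\kappa/2$ and $|\nabla Z_0|\le C\kappa^{-2}$. Since the flow time is at most $\kappa^3$, the coordinate map and its local inverses have derivatives bounded by $P$, up to order $l+5$. We have $X=m(\ell,h)\partial_\ell$, where $m>0$, and the $C^{l+4}$ norms of $m$ and $1/m$ are at most $P$.

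Lift $c$ horizontally to $Y$, then lift the $h$-curves horizontally, and finally act by $\theta\in\bT$. This gives coordinates $(\ell,h,\theta)$ over the annulus, with bounds of the same kind. The point $(\ell+\ell_0,h,\theta)$ equals the point $(\ell,h,\theta+\theta_0)$, for a constant $\theta_0$. Moreover,
\[
\alpha_0=d\theta+b(\ell,h)\,d\ell,\qquad b(\ell,0)=0,\qquad \partial_hb=\varpi(Z_0,\partial_\ell).
\]
By \eqref{model}, the orbits of $\bar V$ solve
\[
\frac{d\theta}{d\ell}=\nu(\ell,h):=\frac1m-b,\qquad \frac{dh}{d\ell}=0 .
\]
So the return map of $\bar V$ to the section $\{\ell=0\}$ is
\[
\bar\cP(\theta,h)=(\theta+\Theta(h),h),\qquad
\Theta(h)=\theta_0+T(E_1+h)-\int_0^{\ell_0}b(\ell,h)\,d\ell .
\]
Since $|\omega'(Z_0,X)|=1$ and $\varpi$ is $0$ or $\omega$, we have $|\varpi(Z_0,X)|\le2$. By (a),
\[
|\Theta'(0)|=\Big|T'-\oint_c\varpi(Z_0,X)\,dt\Big|\ge|T'|-2T\ge1 .
\]
Also $\|\Theta'\|_{l+1}\le P$.

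Next we pass to an iterate and rescale. For an integer $n$, set $y=n\Theta'(0)h$. On $|y|\le3$ we have $|h|\le3/n$, and
\[
\bar\cP^n(\theta,y)=\big(\theta+n\Theta(0)+y+O(P/n),\,y\big),
\]
with the error measured in $C^l$. We fix $n$ so that $3/n<\kappa^3/2$ and this error is less than $\delta_0/2$. This can be done with $n\le P$.

We now compare $V$ with $\bar V$. By \eqref{close}, for large $M$ the orbits of $V$ solve
\[
\frac{d\theta}{d\ell}=\nu+O(P\eps^M),\qquad \frac{dh}{d\ell}=O(P\eps^M),
\]
with errors in $C^{l}$. For $0\le\ell\le(n+1)\ell_0$, substitute $\vartheta=\theta-\int_0^\ell\nu(\ell',h)\,d\ell'$. In the variables $(\vartheta,h)$ the whole right-hand side is $O(P\eps^M)$ in $C^l$, and the time interval has length at most $P$. So for large $M$ the solution maps are $P\eps^M$-close to the identity in $C^l$. Let $\cP$ be the return map of $V$ to $\{\ell=0\}$. We conclude that its first $n+1$ iterates are defined on $|y|\le3$, and that in the coordinates $(\theta,y)$,
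\[
\|\cP^i-\bar\cP^i\|_l\le P\eps^M,\qquad 1\le i\le n+1 .
\]

By \eqref{model}, the restriction of $\Omega_{\beta_*}$ to the section is $(1+e)\,dh\wedge d\theta$, with $\|e\|_{l+1}\le P\eps^M$. We replace $h$ by $\int_0^h(1+e)\,dh$ in the definition of $y$. This changes the coordinates by $O(P\eps^M)$ in $C^{l+1}$, and turns the restriction into a constant multiple of $dy\wedge d\theta$. Over the annulus, $\Omega_{\beta_*}$ has a primitive $\lambda$, and $\cP^*\lambda-\lambda$ is the differential of the integral of $\lambda$ along the orbit segments. As $\cP$ is homotopic to the inclusion, it is exact symplectic.

Fix $M>3A$ so large that all the quantities $P\eps^M$ above tend to $0$ with $\eps$. Then the Invariant Curve Theorem applies to $\Psi=\cP^n$.

Let $\Gamma$ be one of the resulting graphs. By exactness, $\cP(\Gamma)$ meets $\Gamma$. Both curves are invariant under $\Psi$, which is minimal on $\Gamma$. Hence $\cP(\Gamma)=\Gamma$. On $\Gamma$, the map $\cP$ commutes with the Diophantine rotation $\cP^n$, so it is itself a Diophantine rotation in the same coordinate. The orbits through $\Gamma$ therefore form a KAM torus. Choose two of the graphs such that the graphs between them fill positive area. The annulus that they bound is $\cP$-invariant, and the orbits through it form a KAM region.
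\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{average}, the flows of $V_\beta$ and $V$ differ by a conjugacy and a time change, both close to the identity. So $V$ has at least three short orbits, and Lemma \ref{two} excludes alternative (b) of Proposition \ref{twist}. By Lemma \ref{tori}, $V$ has a KAM region, and hence so does $V_\beta$.
\end{proof}

In the proofs below, the integer $k$ of Proposition \ref{key} is increased by a fixed amount.

\begin{proof}[Proof of Theorem \ref{reeb}]
Apply Proposition \ref{normal}, and set $\beta=(S-1)\alpha_0+\eta$. Then $u^*d\alpha=\Omega_\beta$, so $u$ takes the orbits of $V_\beta$ to the Reeb orbits of $\alpha$. We have $H_\beta=S-1$ and
\begin{equation}\label{fiber}
\iota_R\Omega_\beta=-dS+\cF[dS].
\end{equation}
Thus the fiber over a critical point $x$ of $S$ is mapped by $u$ to a closed Reeb orbit of period $S(x)$. In particular, $\alpha$ is Zoll if $S$ is constant.

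Otherwise $\eps=\|dS\|_0>0$. Since $\mathcal{L}_R\eta=\iota_Rd\eta=\cF[dS]$, integration along the fibers gives $\|\tilde\beta\|_0=\|\tilde\eta\|_0\le C\eps$. So \eqref{hyp} holds, and Proposition \ref{key} gives a KAM region.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
Identify a neighborhood of the diagonal in $\Sigma\times\Sigma$ symplectically with a neighborhood of the zero section in $T^*\Sigma$. The graph of $f$ becomes the graph of a small closed $1$-form. This form is exact, because $f$ is Hamiltonian and the flux group of a closed surface is discrete \cite[\S10.2]{MS}. Write it as $dS$, with $\min S=0$. The fixed points of $f$ are the critical points of $S$. In positive genus there are at least three of them, by the Lyusternik--Shnirel'man inequality.

The graphs of $s\,dS$, $0\le s\le1$, define an isotopy $f_s$ from the identity to $f$. For a suitable sign convention it is generated by the Hamiltonians $S\circ j_s$, where $j_s$ sends $f_s(x)$ to the base point of $(x,f_s(x))\in T^*\Sigma$. The distance from $j_s$ to the identity is $O(\|dS\|_0)$ in $C^0$, and $O(\|S\|_2)$ in $C^1$. Hence
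\[
d(S\circ j_s)=dS+O(\|S\|_2\|dS\|_0).
\]
Let $s(t)$ be a fixed smooth nondecreasing function from $[0,1]$ onto $[0,1]$ that is constant near the endpoints. On $Y=\Sigma\times\bT$, put $\beta=s'(t)\,(S\circ j_{s(t)})\,dt$. The return map of $V_\beta$ to $\{t=0\}$ is $f$, and its short orbits correspond to the fixed points of $f$. Moreover,
\[
\|dH_\beta\|_0\ge\|dS\|_0/2>0,\qquad \|\tilde\beta\|_0\le C\|dS\|_0 .
\]
By Proposition \ref{key}, $V_\beta$ has a KAM region, so $f$ is not transitive.

Each torus found in Lemma \ref{tori} fibers over $\bT$ by the function $t$. The fibers are connected, because $t$ has degree one on the loop $\Gamma$. So the torus meets $\{t=0\}$ in an $f$-invariant circle, and these circles fill a set of positive area.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_0$ be a reversible Zoll metric, scaled so that its prime geodesics have length $1$, and let $F$ be a reversible metric close to it. Apply Proposition \ref{normal} to $\alpha_0=\alpha_{F_0}$ and $\alpha=\alpha_F$. Assume that $F$ is not Zoll. Then $S$ is not constant. By \eqref{fiber}, there are closed orbits with the two different periods $\min S$ and $\max S$, both close to $1$. Reversing them, as in \S\ref{sec-geo}, we get four distinct closed orbits of period less than $3/2$. By Theorem \ref{reeb}, the geodesic flow has a KAM region. This proves (1). Neither a periodic flow nor a flow with a KAM region has a dense orbit, and (2) follows.
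\end{proof}

\end{document}
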